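# Howe duality for archimedean exceptional dual pairs with $G_2$

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $G\times G'$ be a dual pair in a Lie group $H$, with maximal compact subgroups $K,K'$. Let $\Omega$ be the Harish-Chandra module of the minimal representation of $H$. For an irreducible $(\mathfrak g,K)$-module $\pi$, the maximal $\pi$-isotypic quotient of $\Omega$ is $\pi\otimes\Theta(\pi)$. The lift $\Theta(\pi')$ of an irreducible $(\mathfrak g',K')$-module is defined in the same way.

We say that **Howe duality holds for $\pi$** if either $\Theta(\pi)=0$, or $\Theta(\pi)$ has a unique irreducible quotient and this quotient has multiplicity one in $\Theta(\pi)$.

Bakić, Loke and Savin [BLS] study the following pairs in the quaternionic groups. Here $G'$ is the split group $G_2$, or its double cover when $r=1$.

| $r$ | $H$ | $G$ | $K$ |
|---|---|---|---|
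| 1 | $\widetilde F_{4,4}$ | $\mathrm{PGL}_2(\mathbb R)$ | $\mathrm O(2)$ |
| 2 | $E_{6,4}\rtimes\langle\iota\rangle$ | $\mathrm{PU}(2,1)\rtimes\langle\iota\rangle$ | $\mathrm U(2)\rtimes\langle\iota\rangle$ |
| 4 | $E_{7,4}$ | $\mathrm{Sp}(2,1)/\pm1$ | $(\mathrm{Sp}(2)\times \mathrm{Sp}(1))/\pm1$ |
| 8 | $E_{8,4}$ | $F_{4,1}$ | $\mathrm{Spin}(9)$ |

### Previous results

- The main theorem of [BLS] says that $\Theta(\pi)$ and $\Theta(\pi')$ have finite length, and it bounds the $K$-multiplicities of $\Theta(\pi')$. For $r=2$, they determine the lifts of cohomological representations under a non-vanishing or unitarizability hypothesis.
- Huang, Pandžić and Savin [HPS] solved the case of compact $G$.
- For the split pairs containing $G_2$, Loke and Savin proved Howe duality for spherical representations in $E_6$ and $E_7$ [LS1]. They recently proved finite length for all representations [LS2].
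- Savin treated real exceptional pairs with one member $\mathrm{SL}_2$ or $\mathrm{PGL}_2$ [S1, S2, S3], and found an isolated failure of Howe duality in [S3].
- Over $p$-adic fields, Howe duality is known for the $G_2$ pairs in $E_6$ and $E_7$ [GS, BS].

To my knowledge, Howe duality for all representations was not known for any archimedean pair consisting of split $G_2$ and a noncompact group.

### New results

**Theorem A.** *For $r=2,4,8$, Howe duality holds for every irreducible $\pi$ and every irreducible $\pi'$. For $r=1$ the same is true with exactly one exception: the lift of the trivial representation of $\mathrm{PGL}_2(\mathbb R)$ has exactly two irreducible quotients, and they are inequivalent. In all cases $\dim\operatorname{Hom}(\Omega,\pi\otimes\pi')\le1$.*

Write $K'$-types as $(x,y)$, where $x$ and $y$ are the highest weights for the short and long root subgroups $\mathrm{SU}_s(2)$ and $\mathrm{SU}_l(2)$. Only types with $x+y\equiv r \pmod 2$ occur in $\Omega$, and we consider only those. Order them lexicographically by $(x+y,y)$, and put
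$$\tau'_{y,k}=(r+y+2k,\ y).$$
Section 3 defines an explicit height on $K$-types and a family $\tau_{y,k}$ with $y,k\ge0$. The word "lowest" always refers to these orders.

**Theorem B.**

1. *Let $\pi\otimes\pi'$ be a quotient of $\Omega$, with $\pi$ non-spherical if $r=1$. Then the lowest types of $\pi$ and $\pi'$ are $\tau_{y,k}$ and $\tau'_{y,k}$ for the same $(y,k)$, and their multiplicities are equal.*
2. *Let $r=1,2$. Then $\Theta(\pi)\ne0$ if and only if some $\tau_{y,k}$ is a lowest type of $\pi$. For $r=1$ this excludes only the sign character.*
3. *Let $r=2,4,8$, and let $(x,y)$ be the lowest type of $\pi'$, with $(r,x,y)\ne(2,2,0)$. Then $\Theta(\pi')\neq0$ if and only if $x\ge y+r$.*

So in each case we determine exactly which representations of the smaller group occur. Corollary 4.1 removes the non-vanishing and unitarizability hypotheses from [BLS, §12].

The same criterion, verified by a different method, applies to the split pair in $E_7$.

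**Theorem C.** *Let $F=\mathbb R$ or $\mathbb C$. For the pair $\mathrm{PGSp}_6(F)\times G_2(F)$ in the split adjoint group $E_7(F)$, Howe duality holds for all irreducible Harish-Chandra modules of both groups.*

The matching of lowest types for this pair is given in Lemma 6.3. The split pairs in $E_6$ and $E_8$ are not treated here.

## 2. A criterion for Howe duality

The following is an abstract form of the "ping-pong" argument of [GS, S1], which goes back to Howe [H].

For a $K$-type $\tau$ put $\Theta(\tau)=\operatorname{Hom}_K(\tau,\Omega)$. For a $K$-module $F$ put $P(F)=U(\mathfrak g)\otimes_{U(\mathfrak k)}F$. Define $\Theta(\tau')$ and $P'(F)$ likewise. If $X\otimes X'$ is a quotient of $\Omega$, there are surjections
$$\Theta(\tau)\to\operatorname{Hom}_K(\tau,X)\otimes X',\qquad \Theta(\tau')\to X\otimes\operatorname{Hom}_{K'}(\tau',X').\tag{1}$$

Suppose we are given *heights* $h$ and $h'$ on the $K$-types and $K'$-types. They take values in one totally ordered set, and the image of $h$ is well ordered. Suppose also that we are given a *matching*, that is, a height-preserving bijection between some $K$-types and some $K'$-types.

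Call $\tau$ **good** if $\Theta(\tau)$ is a quotient of $P'(F)$, where $F$ is a sum of types of height $<h(\tau)$ and, if $\tau$ is matched, at most one copy of its partner. Define good $K'$-types symmetrically.

**Proposition 2.1.** *Let $X\otimes X'$ be a nonzero quotient of $\Omega$, and suppose all types of $X$ and $X'$ are good. Then the matching is a bijection between the lowest types of $X$ and those of $X'$, and corresponding multiplicities are equal and finite. Each of $X,X'$ has a unique irreducible quotient, which has multiplicity one.*

*Proof.* By (1), for each type of either module, the other module has a type of no greater height. So both modules have lowest types, of the same height.

Let $\tau$ be lowest in $X$, with multiplicity $m$. The first map in (1) kills all generators of height $<h(\tau)$. Hence $\tau$ has a partner $\tau'$, and $\operatorname{Hom}_K(\tau,X)\otimes X'$ is generated by the image of one $K'$-map from $\tau'$. This map is a tensor
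$$f\in\operatorname{Hom}_K(\tau,X)\otimes\operatorname{Hom}_{K'}(\tau',X').$$
Its image generates a submodule of $U\otimes X'$, where $\dim U=\operatorname{rank}f$. Therefore $m=\operatorname{rank}f$ is finite, and $m\le[X':\tau']$. By symmetry equality holds.

Now apply this to $X\otimes X'/Y$ for a proper submodule $Y\subset X'$. We get $[X'/Y:\tau']=m$, so $Y$ does not contain $\tau'$. Thus the sum of all proper submodules of $X'$ does not contain $\tau'$. This proves the last assertion for $X'$, and the proof for $X$ is the same. ∎

We shall use the following standard lifting principle. Write $\mathfrak g=\mathfrak k\oplus\mathfrak p$.

**Lemma 2.2.** *Let $X$ have an exhaustive $K$-stable filtration $(X_n)_{n\ge0}$ with $\mathfrak pX_n\subset X_{n+1}$. A graded $K$-equivariant presentation*
$$S(\mathfrak p)\otimes F_1\to S(\mathfrak p)\otimes F_0\to\operatorname{gr}X\to0$$
*lifts to an exact sequence $P(F_1)\to P(F_0)\to X\to0$. In particular, if $Y$ contains no type of $F_1$, then $\operatorname{Hom}_{\mathfrak g,K}(X,Y)=\operatorname{Hom}_K(F_0,Y)$.*

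*Proof.* Lift $F_0$ equivariantly. By induction on degree, $P(F_0)\to X$ is surjective on every filtered piece. So the associated graded of its kernel is the kernel of the graded map. Now lift $F_1$ to that kernel and repeat the argument. ∎

## 3. Generators for the quaternionic pairs

### 3.1. Structure and cited results

Let $[n]$ denote the $\mathrm{SU}(2)$-module of highest weight $n$. Up to isogeny, the connected maximal compact subgroup of $H$ is $\mathrm{SU}_0(2)\times M$, with $M=\mathrm{Sp}(3),\mathrm{SU}(6),\mathrm{Spin}(12),E_7$ respectively. We have $\mathfrak p_H=[1]\otimes V_M$ with $V_M$ symplectic. By [GW],
$$\Omega=\bigoplus_{n\ge0}\Omega_n,\qquad \Omega_n=[r+n]\otimes R_n,$$
where $R_n$ is the $n$-th Cartan power of $V_M$.

The ring $R=\bigoplus R_n$ is a domain. Filter $\Omega$ by $n$. The equivariant map $\mathfrak p_H\otimes\Omega_n\to\Omega_{n+1}$ is unique up to a scalar, and it is nonzero because $\Omega$ is irreducible. So after rescaling, $\mathfrak p_H$ acts on $\operatorname{gr}\Omega$ by the Cartan product in both factors. As in [BLS], $K$ acts trivially on $\Omega_0$.

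Under $\mathrm{SU}_l(2)\times\mathrm{Spin}(r+4)\to M$ we have
$$V_M=([1]_l\otimes T)\oplus\Sigma,$$
where $T$ is the vector representation and $\Sigma$ is a sum of spin representations. Under $\mathrm{Spin}(3)\times K$,
$$T=[2]\oplus E,\qquad \Sigma=[1]\otimes\mathfrak p,\qquad\dim E=r+1.$$
The group $\mathrm{SU}_s(2)$ is diagonal in $\mathrm{SU}_0(2)\times\mathrm{Spin}(3)$ [BLS, §5]. The subspace $\mathfrak p\subset\mathfrak p_H$ is the $\mathrm{SU}_s(2)$-invariant part of $[1]\otimes\Sigma$. The subspace $\mathfrak p'$ is the type $(3,1)$ in $[1]\otimes[1]_l\otimes[2]$.

Let $e\in E$ and $s\in\mathfrak p$ be highest weight vectors. For $y,k\ge0$, with $k\le1$ if $r=1$, let $\tau_{y,k}$ be the $K$-type generated by $e^y\otimes s^k$ in $S^yE\otimes S^k\mathfrak p$. Its highest weight in the four cases is
$$2y+k,\qquad (y+k,-y),\qquad (y+k,y;k),\qquad (y+\tfrac k2,\tfrac k2,\tfrac k2,\tfrac k2).$$
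Each $\tau_{y,k}$ occurs in $\Omega_{y+k}$, since $R$ is a domain.

For $r=2$, the weights $(a,b)$ and $(-b,-a)$ belong to the same $K$-type. The weight $(a,-a)$ has two extensions $(a,-a)^\pm$, with $(a,-a)^+=\tau_{a,0}$.

The centralizer of $K$ is $\mathrm{Spin}(4,3)\supset G'$, up to covering. Let $A(m,j;N)$ be its quaternionic module, denoted $\mathbf A(\mathrm{Spin}(4,3),(m,j)[N+2])$ in [BLS]. By [BLS, §4], it has a unique irreducible quotient $\sigma(m,j;N)$, and
$$\operatorname{gr}A(m,j;N)=\bigoplus_{i\ge0}[N+i]\otimes S^i([1]_l\otimes[2])\otimes([m]_l\otimes[j]),$$
with the natural multiplication.

The main input from [BLS, §§7–10] is that **$\Theta(\tau)$ is zero or equal to $\sigma(m,j;r+n)$**, with $n,m,j$ as in the table below. It is zero if $m<0$. The last column is our definition of $h$.

| $r$ | $\tau$ | $n$ | $(m,j)$ | $h(\tau)$ |
|---|---|---|---|---|
| 1 | $\tau_{y,k}$ | $y+k$ | $(y,k)$ | $(n,2y+k)$ |
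| 1 | sgn | $2$ | $(0,0)$ | $(n,0)$ |
| 2 | $(a,b)$, $a\ge b>0$ | $a+b$ | $(0,a-b)$ | $(n,a-b)$ |
| 2 | $(a,b)$, $a>-b\ge0$, or $(a,-a)^+$ | $a$ | $(-b,a+b)$ | $(n,a-b)$ |
| 2 | $(a,-a)^-$ | $a+1$ | $(a-1,0)$ | $(a,2a)$ |
| 4 | $(a,b;c)$, $c\le a-b$ | $a$ | $(b,c)$ | $(n,a+b)$ |
| 4 | $(a,b;c)$, $c\ge a-b$ | $\frac{a+b+c}2$ | $(\frac{a+b-c}2,a-b)$ | $(n,a+b)$ |
| 8 | $(a,b,c,d)$ | $a+b$ | $(a-b,2d)$ | $(n,2a)$ |

Order $\mathbb Z^2$ lexicographically and put
$$h'(x,y)=\Big(\frac{x+y-r}2,\frac{x+3y-r}2\Big).$$
This gives the order used in the introduction. Match $\tau_{y,k}$ with $\tau'_{y,k}$. Both have height $(y+k,2y+k)$.

**Lemma 3.1.** *Every type in $E^{\otimes u}\otimes\mathfrak p^{\otimes v}$ has height at most $(u+v,2u+v)$. In $S^uE\otimes S^v\mathfrak p$, equality holds only for a single copy of $\tau_{u,v}$. If $r=1$ and $v\ge2$, it never holds.*

*Proof.* For $r=1$, the weights of $E$ and $\mathfrak p$ are $\pm2$ and $\pm1$. A type of weight $w$ other than sgn has height $(\lceil w/2\rceil,w)$. The type sgn can occur only if $u+v\ge2$. The claim follows.

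For $r\ge2$, the first coordinate of $h$ is $\max(|a|,|b|,|a+b|)$, $\max(a,\frac{a+b+c}2)$ or $a+b$. These functions are sublinear, and the second coordinate is linear. The two coordinates are bounded by $1,2$ on the weights of $E$ and by $1,1$ on those of $\mathfrak p$. This gives the inequality.

Suppose the second coordinate equals $2u+v$. Then the highest weight vector lies in $e^u\otimes S^v\mathfrak p_1$, where $\mathfrak p_1\subset\mathfrak p$ is spanned by the weights with second coordinate $1$. For the corresponding Levi subgroup of $K^\circ$, the module $\mathfrak p_1$ is a sum of two characters, the $2\times2$ matrices, or the spin module of $\mathrm{Spin}(7)$.

In each case the highest weight vectors of $S^v\mathfrak p_1$ are the $q^ts^{v-2t}$. Here $q$ is a quadratic element with the same weight as $e$, and for $r=2$ there are two choices of $s$, exchanged by $\iota$. The first coordinate is then $u+v-t$, so equality forces $t=0$. ∎

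### 3.2. The $K$-types

In the next lemma, a type with a negative entry is zero.

**Lemma 3.2.** *For $N\ge1$ there is an exact sequence $P'(F_1)\to P'(F_0)\to A(m,j;N)\to0$ with*
$$F_0=\big((N,0)\oplus(1-N,1)\big)\otimes(j,m),\qquad F_1=\big((N-3,1)\oplus(4-N,0)\big)\otimes(j,m).$$
*The two summands of $F_0$ have degrees $0$ and $1$.*

*Proof.* On $\mathbb P^1$ put $\mathcal E=[1]_l\otimes[2]\otimes\mathcal O(1)$. Then
$$\operatorname{gr}A=H^0(S(\mathcal E)(N))\otimes(j,m),\qquad H^1(S(\mathcal E)(N))=0.$$
At a point of $\mathbb P^1$, the map $[3]\otimes\mathcal O\to[2]\otimes\mathcal O(1)$ is the corresponding directional derivative of binary cubics. It is onto, with kernel $\mathcal O(-3)$. So we have an exact sequence
$$0\to\xi\to\mathfrak p'\otimes\mathcal O\to\mathcal E\to0,\qquad\xi=[1]_l\otimes\mathcal O(-3).$$
By the Kempf–Weyman theorem [W, Theorem 5.1.2], $H^0(S(\mathcal E)(N))$ has a minimal free resolution over $S(\mathfrak p')$ whose $i$-th term is generated by
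$$H^0(\Lambda^i\xi(N))\oplus H^1(\Lambda^{i+1}\xi(N)),$$
in degrees $i$ and $i+1$. Take $i=0,1$ and apply Lemma 2.2. ∎

For $N\ge2$, the statement about $F_0$ is [BLS, Theorem 5.1]. The second generator for $N=1$ causes the exception in Theorem A.

**Proposition 3.3.** *Every $K$-type is good, except possibly the trivial type when $r=1$.*

*Proof.* Outside this case $N=r+n\ge2$, so $\Theta(\tau)$ is a quotient of $P'((N,0)\otimes(j,m))$. The highest type among the generators is $(r+n+j,m)$. It occurs once, and the first coordinate of its height is $(n+m+j)/2$.

For $\tau=(a,-a)^-$ this type has height $(a,2a-1)<h(\tau)$. In every other row of the table, $m+j\le n$, with equality exactly when $\tau=\tau_{m,j}$. In that case the highest type is $\tau'_{m,j}$. ∎

### 3.3. The $K'$-types

Let $R^+=\bigoplus_yR^+_y$ be the ring of $\mathrm{SU}_l(2)$-highest vectors in $R$, where $y$ is the weight. Identify $T$ with the highest vectors in $[1]_l\otimes T$.

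We claim that the map
$$S(T)\otimes S(\Sigma)\longrightarrow R^+\tag{2}$$
is onto. By classical invariant theory, the highest vectors in $S([1]_l\otimes T)$ are generated by $T$ and the $2\times2$ minors $\Lambda^2T$. The subspace $\mathfrak m\subset\mathfrak{sp}(V_M)=S^2V_M$ maps to zero in $R_2$, because $R_2$ is irreducible and is not the adjoint module. Its part $\mathfrak{so}(T)$ expresses each minor as an element of $S^2\Sigma$. This proves the claim.

For a graded $S(\Sigma)$-module $L$, put $L^\natural=\bigoplus_n[r+n]\otimes L_n$. This is an exact functor to $S(\mathfrak p)$-modules, and
$$\operatorname{gr}\Theta((x,y))=\operatorname{Hom}_{\mathrm{SU}_s(2)}([x],(R^+_y)^\natural).$$

**Lemma 3.4.** *Let $U$ be a $\mathrm{Spin}(3)\times K$-module placed in degree $d\geq0$. Then $(S(\Sigma)\otimes U)^\natural$ is free over $S(\mathfrak p)$ on*
$$\bigoplus_{v\ge0}[r+d+2v]\otimes S^v\mathfrak p\otimes U.$$

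*Proof.* The module is $H^0(\mathbb P^1,S(\Sigma\otimes\mathcal O(1))(r+d))\otimes U$. The exact sequence
$$0\to\mathfrak p\otimes\mathcal O\to\Sigma\otimes\mathcal O(1)\to\mathfrak p\otimes\mathcal O(2)\to0$$
gives an increasing filtration of this sheaf by $S(\mathfrak p)$-submodules. The quotients are $S(\mathfrak p)\otimes S^v\mathfrak p\otimes\mathcal O(r+d+2v)$. They have no $H^1$, and their sections are free over $S(\mathfrak p)$. ∎

Suppose the $\mathrm{Spin}(3)$-weights of $U$ are at most $w$. By the Clebsch–Gordan rule, the $v$-th summand can contain $[r+y+2k]$ only if
$$2v\le y+2k+w-d.\tag{3}$$

**Proposition 3.5.** *Every $K'$-type $\tau'_{y,k}$, $k\in\mathbb Z$, is good.*

*Proof.* By (2), we obtain generators $F_0$ for $\Theta(\tau'_{y,k})$ by applying Lemma 3.4 with $d=y$ and
$$U=S^yT=\bigoplus_iS^i[2]\otimes S^{y-i}E.$$
By (3), $F_0$ is a sum of copies of $S^{y-i}E\otimes S^v\mathfrak p$ with $v\le k+i$. By Lemma 3.1, their types have height at most $(y+k,2y+k-i)$.

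So the terms with $i>0$ lie strictly below $h'(\tau'_{y,k})$. The term $i=0$ contributes one copy of $S^yE\otimes S^k\mathfrak p$ if $k\ge0$, and nothing otherwise. The second assertion of Lemma 3.1 finishes the proof. ∎

Propositions 2.1, 3.3 and 3.5 prove Theorem A for $r\ge2$, Theorem B(1), and the "only if" parts of Theorem B(2) and B(3).

## 4. Non-vanishing

### Proof of Theorem B(2)

Let $r\le2$. Then $T\oplus\Sigma$ is the sum of the fundamental representations of $\mathrm{Spin}(5)$ or $\mathrm{Spin}(6)$. The relations $\mathfrak m\subset S^2V_M$ show that the kernel of (2) contains:

- the invariant in $S^2T$, which comes from $\mathfrak{su}_l(2)$;
- the complement $\Sigma'\cong[1]\otimes\mathfrak p$ of the Cartan components in $T\otimes\Sigma$, which comes from the summand $[1]_l\otimes\Sigma'$ of $\mathfrak m$;
- for $r=2$, the $\mathrm{Spin}(6)$-invariant in $S^2\Sigma$, which comes from the centre of $\mathfrak s(\mathfrak u(2)+\mathfrak u(4))$.

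These are all the non-Cartan components of $S^2(T\oplus\Sigma)$. By Kostant's theorem on quadratic relations [P, Chapter 10], the quotient by them is the sum of all irreducible representations of $\mathrm{Spin}(r+4)$, each taken once. Its highest weight vectors are monomials, so it injects into the domain $R^+$. Hence these relations generate the kernel of (2).

By Lemma 3.4, the relations $F_1$ among the generators $F_0$ of Proposition 3.5 therefore come from the following modules $U$.

| $U$ | $d$ | bound (3) | height at most |
|---|---|---|---|
| $S^{y-2}T$ | $y$ | $v\le k+i$ | $(y+k-2,\,2y+k-4)$ |
| $S^{y-1}T\otimes\Sigma'$ | $y+1$ | $v\le k+i$ | $(y+k,\,2y+k-1)$ |
| $S^yT\otimes\chi$, if $r=2$ | $y+2$ | $v\le k+i-1$ | $(y+k-1,\,2y+k-1)$ |

Here $i$ is again the degree in $[2]\subset T$. The character $\chi$ of $K/K^\circ$ does not affect heights when $r=2$.

All these heights are below $h(\tau_{y,k})$, while $F_0$ contains $\tau_{y,k}$. If $\tau_{y,k}$ is a lowest type of $\pi$, Lemma 2.2 gives a nonzero map $\Theta(\tau'_{y,k})\to\pi$. Since $\Theta(\tau'_{y,k})$ is a $(\mathfrak g,K)$-summand of $\Omega$, we get $\Theta(\pi)\ne0$.

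For $r=1$, the only unmatched type is sgn. An irreducible module containing sgn is either the sign character or contains the lower type $\mathfrak p\otimes\mathrm{sgn}\cong\mathfrak p$. ∎

For $r=1$, the cases $(y,k)=(0,0),(1,-1),(0,1)$ have $F_1=0$. Therefore
$$\Theta((1,0))=P(\mathbf 1),\qquad\Theta((0,1))=P(\mathbf 1),\qquad\Theta((3,0))=P(\mathfrak p).\tag{4}$$
These are isomorphisms of filtered modules, with generators in degrees $0,1,1$.

### Proof of Theorem B(3)

The module $A(m,j;N)$ is obtained by a Zuckerman functor from a generalized Verma module. The two modules have the same raising and lowering maps on their multiplicity spaces [BLS, §4.3], so they have the same lattice of submodules. It follows that every composition factor of $A(m,j;N)$ other than $\sigma(m,j;N)$ is some $\sigma(m',j';N')$ with $N'>N$.

The infinitesimal character is
$$\tfrac12(N+m-1,\ N-m-3,\ j+1),\tag{5}$$
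up to signed permutations [BLS, §7]. The first two entries in the parentheses have sum $2N-4$ and difference $2m+2$.

Let $\pi'$ have lowest type $\tau'_{y,k}$ with $k\ge0$. Put $N=r+y+k$ and $A=A(y,k;N)$. Our hypothesis gives $N\ge3$. In Lemma 3.2, $F_0$ then contains $\tau'_{y,k}=(N+k,y)$, and every type of $F_1$ has a smaller sum of entries. So there is a nonzero $\mathfrak g'$-map $A\to\pi'$.

It remains to show that this map factors through $\sigma(y,k;N)=\Theta(\tau_{y,k})$. The entries of (5) are
$$(r-1+2y+k,\ r-3+k,\ k+1).$$
If $r\ge4$, the sum of the first two is already as large as possible, so $A$ is irreducible.

If $r=2$, the only rearrangement with a larger sum and a positive difference is $(2y+k+1,k+1,|k-1|)$. It has $N'=N+1$, $m'=y-1$ and $j'\le k$. By Lemma 3.2, such a factor is generated by types of height at most $(y+k,2y+k-1)$. It therefore has no nonzero map to $\pi'$.

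In both cases the map factors, and so $\Theta(\pi')\neq0$. ∎

**Corollary 4.1.** *Let $r=2$, and let $\pi_X,\pi'_X$ be the cohomological representations of $\mathrm{PU}(2,1)$ and $G_2$ in [BLS, Theorem 12.1]. For $X=A,C,AC$ we have $\Theta(\pi'_X)\cong\pi_X\oplus\pi_X^\iota$, and $\pi'_X$ is the unique irreducible quotient of $\Theta(\pi_X)$. Moreover $\Theta(\pi_B)=0$.*

*Proof.* The cited theorem gives the first isomorphism provided $\Theta(\pi'_X)\ne0$. We check this using the cones of types in [BLS, §11], with parameters $a\ge b\ge0$.

The types of $\pi'_A$ arise from $(6+a+2b,a+2)$ by adding $(3,\pm1)$ and $(\pm1,1)$. Each of these raises the height. The types of $\pi'_C$ and $\pi'_{AC}$ arise from $(8+2a+b,b)$ and $(3a+7,a+1)$ by adding vectors among $(3,\pm1)$ and $(1,\pm1)$. None of these decreases $x-y$.

So in each case the lowest type has $x-y\ge4$, and Theorem B(3) applies. By Frobenius reciprocity, $\Theta(\pi_X)$ is the lift of the irreducible $G$-module $\pi_X\oplus\pi_X^\iota$. Theorem A now gives the second assertion. Finally, every $\mathrm U(2)$-type of $\pi_B$ has positive second entry, so none is matched. ∎

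## 5. The case $r=1$

We complete the proof of Theorem A. We use the correspondence of infinitesimal characters [HPS, Li; see BLS, §1]: the Casimir element $c$ of $\mathfrak g$ acts on $\Omega$ as an element of $Z(\mathfrak g')$. Note also that $P(\mathbf 1)^K=\mathbb C[c]\cdot1$.

Put $A=A(0,0;1)$. By (5), its only possible additional composition factor is $\sigma(0,0;3)$. This cannot occur, because $S^2([1]_l\otimes[2])$ has no invariant vector. Hence $\Omega^K=A$, and Lemma 3.2 gives
$$P'((3,0))\to P'((1,0)\oplus(0,1))\to\Omega^K\to0.\tag{6}$$

**Lifts from $G'$.** If $\pi'$ contains neither $(1,0)$ nor $(0,1)$, then (1) and (6) show that $\Theta(\pi')^K=0$. So Proposition 2.1 applies. Otherwise, by (4), $\Theta(\pi')$ is a quotient of $P(\mathbf 1)$ on which $c$ is a scalar. If it is nonzero, it is generated by a type of multiplicity one, so Howe duality holds.

**Lifts from $G$.** If $\pi$ is not spherical, Proposition 2.1 applies. Let $\pi$ be spherical. By (4) and the see-saw identity
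$$[\Theta(\pi):\tau']=\dim\operatorname{Hom}_{\mathfrak g,K}(\Theta(\tau'),\pi),$$
each of $(1,0)$ and $(0,1)$ occurs exactly once in $\Theta(\pi)$.

*Case 1: $\pi$ is nontrivial.* It suffices to show that every nonzero quotient $X'$ of $\Theta(\pi)$ contains $(1,0)$. Suppose one does not. Then $\Omega\to\pi\otimes X'$ kills $\Omega_0$.

The module $\pi$ contains the type $\mathfrak p=\tau_{0,1}$, whose lift is generated by $(3,0)\oplus(1,0)$. Hence $X'$ contains $(3,0)$. So the $(3,0)$-isotypic part of $\Omega^K$ has nonzero image in $\pi\otimes X'$.

The space $(S(\mathfrak p)\otimes\mathfrak p)^K$ is free over $S(\mathfrak p)^K$ on one generator of polynomial degree one. By (4), this isotypic part is therefore generated over $\mathbb C[c]$ by the unique copy of $(3,0)$ in $\Omega^K_{\le2}$. We reach a contradiction by showing that this copy lies in $U(\mathfrak g')\Omega_0$. It is enough to find $(3,0)$ in $S^2(\mathfrak p')\Omega_0\subset\operatorname{gr}_2A$.

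Take $\mathrm{SU}_l(2)$-invariants. The multiplication map becomes
$$\Lambda^2[3]\otimes[1]\to[3]\otimes\Lambda^2[2].$$
In monomial bases $u,v$ of $[1]$ and $e_0,e_1,e_2$ of $[2]$, the subspace $[3]\subset[1]\otimes[2]$ contains
$$f_0=ue_0,\qquad f_1=ve_0+2ue_1,\qquad f_2=2ve_1+ue_2.$$
We compute
$$(f_0\wedge f_1)v\mapsto2u^2v\,e_0\wedge e_1,\qquad(f_0\wedge f_2)u-(f_0\wedge f_1)v\mapsto u^3\,e_0\wedge e_2.$$
These two vectors span the weight $3$ space of the target $[5]\oplus[3]\oplus[1]$. So the image contains $[3]$, as required.

*Case 2: $\pi$ is trivial.* By (4), $\Theta(\pi)$ does not contain $(3,0)$. By (6), the two generators of $\Omega^K$ can therefore be mapped to $\Theta(\pi)$ independently. Let $\psi_1:\Omega^K\to\Theta(\pi)$ be a $\mathfrak g'$-map that is nonzero on the generator $(1,0)$ and zero on the generator $(0,1)$. Define $\psi_2$ the other way round. Let $Y_i$ be the image of $\psi_i$.

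By (4), the $(0,1)$-isotypic part of $\Omega^K$ is obtained from the generator $(0,1)$ by applying $\mathbb C[c]$. Since $c$ acts through $Z(\mathfrak g')$, the map $\psi_1$ kills this whole isotypic part. So $Y_1$ contains $(1,0)$ but not $(0,1)$. Likewise, $Y_2$ contains $(0,1)$ but not $(1,0)$.

By (1) and (6), these two types generate $\Theta(\pi)$. Hence each of $\Theta(\pi)/Y_1$ and $\Theta(\pi)/Y_2$ is generated by one of them, with multiplicity one, and omits the other. This gives two inequivalent irreducible quotients. There are no others, since every irreducible quotient contains one of the two types, and each type occurs only once. Theorem A is proved. ∎

## 6. The pair $\mathrm{PGSp}_6\times G_2$

Write
$$\mathfrak e_7=\mathfrak{sp}_6\oplus\mathfrak g_2\oplus(J\otimes V),\qquad\dim J=14,\quad\dim V=7.$$
For $F=\mathbb C$, identify both $\mathfrak k_H$ and $\mathfrak p_H$ with $\mathfrak e_7$. For $F=\mathbb R$, the Cartan involutions give $J=J_+\oplus J_-$ and $V=V_+\oplus V_-$, and
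$$\mathfrak p_H=\mathfrak p\oplus\mathfrak p'\oplus(J_-\otimes V_+)\oplus(J_+\otimes V_-).$$
Here $V_+=(2,0)$ and $V_-=(1,1)$. Under $K^\circ=\mathrm U(3)/\pm1$, the module $J_+$ has highest weight $(1,0,-1)$, and $J_-$ has highest weights $(1,1,0)$ and $(0,-1,-1)$. The other component of $K$ acts on $K^\circ$ by complex conjugation.

In both cases we take $\Omega$ spherical for the full maximal compact subgroup $K_H$. Then $\operatorname{gr}\Omega=R=\bigoplus R_n$, where $R_n$ now denotes the $n$-th Cartan power of $\mathfrak p_H$. See [LS2, §4] over $\mathbb R$ and [Ga] over $\mathbb C$. We realize $R_n$ as the span of the tensors $X^{\otimes n}$, with $X$ in the cone of highest weight vectors of $\mathfrak p_H$.

Normalize the invariant forms on $\mathfrak{sp}_6$ and $\mathfrak g_2$ so that short roots have squared length $2$. Let the heights $h,h'$ be the eigenvalues of the resulting Casimir operators $C_{\mathfrak k},C_{\mathfrak k'}$. Over $\mathbb C$, both $J$ and $V$ have height $12$. Over $\mathbb R$,
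$$h(a,b,c)=a^2+b^2+c^2+2(a-c),\qquad h'(x,y)=\tfrac12\big(x(x+2)+3y(y+2)\big).$$
So $J_-$ and $V_+$ have height $4$, while $J_+$ and $V_-$ have height $6$.

Put $\Delta=C_{\mathfrak k}-C_{\mathfrak k'}$. In both cases $\Delta$ is a positive scalar on $\mathfrak p$, a negative scalar on $\mathfrak p'$, and **zero on the rest of $\mathfrak p_H$**.

### 6.1. A Casimir identity

Let $B$ be the invariant form on $\mathfrak e_7$ for which roots have squared length $2$. Let $X\mapsto -X^*$ be the conjugation for a compatible compact form, and put $\langle X,Y\rangle=B(X,Y^*)$. Choose Hermitian bases $Z_a$ of $\mathfrak{sp}_6$ and $Z'_b$ of $\mathfrak g_2$, orthonormal for the normalized forms. Over $\mathbb R$, choose them adapted to the Cartan decompositions.

**Lemma 6.1.** *The quadratic form $D(X)=\sum_a B(Z_a,X)^2-\sum_b B(Z'_b,X)^2$ vanishes on the minimal nilpotent orbit.*

*Proof.* The quadrics vanishing on the orbit form the module $\mathbf 1\oplus\mathbf{1539}\cong\Lambda^2\mathbf{56}$. Under the dual pair, $\mathbf{56}=(\mathbf 6\otimes\mathbf 7)\oplus\mathbf{14}'$ is a sum of two inequivalent symplectic modules. So the invariant quadrics vanishing on the orbit form a plane in the three-dimensional space of all invariant quadrics. Hence some nonzero combination $\alpha\sum_a+\alpha'\sum_b$ of the two sums vanishes on the orbit.

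The highest and lowest weight vectors $e,f$ of $J\otimes V$ are opposite root vectors of $\mathfrak e_7$. On the $\mathfrak{sl}_2$ that they generate, our quadric vanishes on the nilpotent cone, so it is a multiple of $B$. Its radical contains $e$, so this multiple is zero. Evaluating at $[e,f]$ gives $\alpha+\alpha'=0$, because the highest weights of $J$ and $V$ are both short roots. ∎

Let $Q,Q'$ be the orthogonal projections onto $\mathfrak p,\mathfrak p'$ in the first tensor factor.

**Proposition 6.2.** *For $n\ge1$ there are constants $a_n,a_n'>0$ such that*
$$\langle\Delta t,t\rangle=a_n\|Qt\|^2-a'_n\|Q't\|^2\qquad(t\in R_n).$$

*Proof.* Let $X$ be a unit vector in the cone, and put $H_X=[X,X^*]\in\mathfrak k_H$. Then $(X,H_X,X^*)$ is a root $\mathfrak{sl}_2$-triple. For $Z\in\mathfrak k_H$ we have $\langle[Z,X],X\rangle=B(Z,H_X)$. Expanding the Casimir operators on a tensor power gives
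$$\langle\Delta X^{\otimes n},X^{\otimes n}\rangle=n\langle\Delta X,X\rangle+n(n-1)D(H_X).$$
By Lemma 6.1, $D$ is a multiple of $B$ on this $\mathfrak{sl}_2$. Since $B(H_X,H_X)=2B(X,X^*)$, we get
$$D(H_X)=2\sum_a|B(Z_a,X)|^2-2\sum_b|B(Z'_b,X)|^2.$$
Thus both $D(H_X)$ and $\langle\Delta X,X\rangle$ have the form $b\|QX\|^2-b'\|Q'X\|^2$, with constants $b,b'>0$. This proves the identity for $t=X^{\otimes n}$.

Now evaluate the difference of the two Hermitian forms on $(X^{\otimes n},Y^{\otimes n})$. The result is holomorphic in $X$, antiholomorphic in $Y$, and zero for $X=Y$. The cone is irreducible, so it vanishes identically. ∎

Since $R_n\subset\mathfrak p_H\otimes R_{n-1}$, the orthogonal complement of $\mathfrak p'R_{n-1}$ in $R_n$ is $R_n\cap\ker Q'$. By Proposition 6.2, every type $\tau\otimes\tau'$ in this complement has $h'(\tau')\le h(\tau)$. Equality holds only inside the space of *joint harmonics*
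$$\mathcal H_n=R_n\cap(J\otimes V)^{\otimes n}.$$
The symmetric statement holds for $\mathfrak pR_{n-1}$. By Lemma 2.2, the next lemma therefore shows that all types are good. Theorem C then follows from Proposition 2.1.

### 6.2. Joint harmonics

Let $x_1,x_2$ be the two highest weights of $J$, and let $v_1,v_2$ be those of $V$.

**Lemma 6.3.** *The module $\bigoplus_n\mathcal H_n$ embeds in the multiplicity-free sum of the $\tau\otimes\tau'$ in the following matching.*

- *Over $\mathbb C$: $\ ax_1+bx_2\leftrightarrow av_1+bv_2$ for $a\ge b\ge0$.*
- *Over $\mathbb R$: $\ (p+q,p,-q)\leftrightarrow(2p+q,q)$ for $p>0$, $q\ge0$, and $(a+b,-b,-a)\leftrightarrow(a-b,a+b)$ for $a\ge b\ge0$. When $b=0$, the extension to $K$ is the Cartan component of $S^aJ_+$.*

*Proof.* **Degree two over $\mathbb C$.** The Casimir eigenvalues are as follows.

| module | eigenvalues |
|---|---|
| $S^2V=\mathbf{27}+\mathbf 1$ | $28,\ 0$ |
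| $S^2J=\mathbf{90}+\mathbf{14}+\mathbf 1$ | $28,\ 12,\ 0$ |
| $\Lambda^2V=\mathbf{14}+\mathbf 7$ | $24,\ 12$ |
| $\Lambda^2J=\mathbf{70}+\mathbf{21}$ | $24,\ 16$ |

By Proposition 6.2, $\Delta=0$ on $\mathcal H_2$. The invariant line of $S^2(J\otimes V)$ is not in $R_2$, because $B$ vanishes on $R_2$. Hence
$$\mathcal H_2\subset(\mathbf{90}\otimes\mathbf{27})\oplus(\mathbf{70}\otimes\mathbf{14}).$$

Let $\gamma$ be the Casimir tensor $\sum Z_a\otimes Z_a$ or $\sum Z_b'\otimes Z_b'$, and let $s_{ij}$ be the transposition of two factors. The real $R_n$ is contained in the complex one. So over either field, every $t\in\mathcal H_n$ satisfies
$$\gamma_{ij}t=(1+s_{ij})t\qquad(i\ne j).\tag{7}$$
This holds both for the operators acting on the $J$ factors alone and for those acting on the $V$ factors alone.

**The complex case.** Decompose $S^n(J\otimes V)=\bigoplus_\lambda S_\lambda J\otimes S_\lambda V$. On solutions of (7), each Casimir operator equals
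$$12n+n(n-1)+2\sum_{i<j}s_{ij}.$$
On a tensor alternating in three factors, the Casimir operator of those factors would be $36$. This is not an eigenvalue on $\Lambda^3V=\mathbf{27}+\mathbf 7+\mathbf 1$. So only $\lambda=(a,b)$ occurs.

For this $\lambda$ we have $2\sum s_{ij}=a(a-1)+b(b-3)$. The eigenvalue is therefore
$$2(a^2+ab+b^2)+10a+8b,$$
which is the height of both $ax_1+bx_2$ and $av_1+bv_2$. These weights have multiplicity one in $S_\lambda J$ and $S_\lambda V$, and they dominate all other weights there. Every other constituent has smaller height. This proves the claim.

**The real case.** Consider the component of $t$ in
$$(J_-\otimes V_+)^{\otimes p}\otimes(J_+\otimes V_-)^{\otimes q},\qquad p+q=n.$$
It is invariant under $S_p\times S_q$, and these components determine $t$. Each component satisfies (7), because the operators on one set of factors commute with the parity projections on the other set.

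Let $\gamma^0$ be the part of $\gamma$ coming from $\mathfrak k$ or $\mathfrak k'$. It preserves both parities, while $\gamma-\gamma^0$ reverses both. So (7) gives
$$\gamma^0_{ij}=1+s_{ij}\ \text{ for equal parities},\qquad\gamma^0_{ij}=1\ \text{ for opposite parities}.\tag{8}$$
On the $V$ side, the eigenvalues of $\gamma^0$ are as follows.

| module | eigenvalues |
|---|---|
| $V_+\otimes V_+=(4,0)+(2,0)+(0,0)$ | $2,\ -2,\ -4$ |
| $V_+\otimes V_-=(3,1)+(1,1)$ | $1,\ -2$ |
| $V_-\otimes V_-=(2,2)+(0,2)+(2,0)+(0,0)$ | $2,\ 0,\ -4,\ -6$ |

Thus (8) allows only $(4,0)$, $(3,1)$, $(2,2)$ and $(0,2)$. Write $V_+=S^2[1]_s$ and $V_-=[1]_s\otimes[1]_l$. Then the component is symmetric in all its $\mathrm{SU}_l(2)$ indices. If $p>0$, it is also symmetric in all its $\mathrm{SU}_s(2)$ indices.

*Suppose $p>0$.* The $V$ part is $(2p+q,q)$, and the $J$ part lies in $S^pJ_-\otimes S^qJ_+$. By (8), the $J$ part has height
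$$\eta=2(p^2+pq+q^2)+2p+4q.$$
Split $S^pJ_-$ according to the two summands of $J_-$. The $i$-th piece of $S^pJ_-\otimes S^qJ_+$ has the top weight
$$i(1,1,0)+(p-i)(0,-1,-1)+q(1,0,-1),$$
with multiplicity one and height $\eta-6i(p-i)$. So only the Cartan components for $i=0$ and $i=p$ can occur. Together they form the single $K$-type $(p+q,p,-q)$.

*Suppose $p=0$.* By Schur–Weyl duality for $[1]_s^{\otimes q}$, the component lies in
$$\bigoplus_{a+b=q}S_{(a,b)}J_+\otimes(a-b,a+b).$$
By (8), the $J$ part of the $(a,b)$ term has height
$$\eta=2(a^2+ab+b^2)+4a+2b.$$
Every weight of $S_{(a,b)}J_+$ is dominated by one of the dominant weights
$$a(1,0,-1)+i(1,-1,0)+(b-i)(0,1,-1),\qquad0\le i\le b.$$
These have height $\eta-6i(b-i)$, and those with $i=0$ or $i=b$ have multiplicity one. So only the single $K$-type $(a+b,-b,-a)$ can occur, and it occurs at most once.

The listed $K$-types are pairwise distinct, as are the listed $K'$-types. This proves the lemma, and with it Theorem C. ∎

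## References

[BLS] P. Bakić, H. Y. Loke, G. Savin, *Exceptional dual pair correspondences; case of real groups of split rank one*, arXiv:2508.01551.

[BS] P. Bakić, G. Savin, *Howe duality for a quasi-split exceptional dual pair*, arXiv:2112.02760.

[Ga] D. Garfinkle, *A new construction of the Joseph ideal*, thesis, MIT, 1982.

[GS] W. T. Gan, G. Savin, *Howe duality and dichotomy for exceptional theta correspondences*, arXiv:2102.00372.

[GW] B. Gross, N. Wallach, *On quaternionic discrete series representations, and their continuations*, J. reine angew. Math. 481 (1996), 73–123.

[H] R. Howe, *Transcending classical invariant theory*, J. Amer. Math. Soc. 2 (1989), 535–552.

[HPS] J.-S. Huang, P. Pandžić, G. Savin, *New dual pair correspondences*, Duke Math. J. 82 (1996), 447–471.

[Li] J.-S. Li, *The correspondences of infinitesimal characters for reductive dual pairs in simple Lie groups*, Duke Math. J. 97 (1999), 347–377.

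[LS1] H. Y. Loke, G. Savin, *Duality for spherical representations in exceptional theta correspondences*, arXiv:1705.07145.

[LS2] H. Y. Loke, G. Savin, *A finiteness result for split exceptional dual pairs*, arXiv:2610.38222.

[P] C. Procesi, *Lie Groups: An Approach through Invariants and Representations*, Springer, 2007.

[S1] G. Savin, *Howe duality for the dual pair $SL_2(\mathbb R)\times F_{4,1}$: a ping-pong of $K$-types*, arXiv:2508.12534.

[S2] G. Savin, *Long-root $SL_2$ dual pairs in split exceptional groups: Compact types, cone geometry, and theta correspondence*, arXiv:2611.08716.

[S3] G. Savin, *The split exceptional theta correspondence for $\mathrm{PGL}_2\times F_4$*, arXiv:2611.36739.

[W] J. Weyman, *Cohomology of Vector Bundles and Syzygies*, Cambridge University Press, 2003.
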